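\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\Store}{\textsc{Store}}
\newcommand{\nil}{\mathtt{nil}}

\title{Visibility and the cost of first-order store}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With first-order store a program may update data, but not pointers. We
determine, up to doubly logarithmic factors, how much time this restriction
can cost in on-line computation. A problem over a finite alphabet that is
solved in real time with higher-order store requires time
$\Omega(n\log n/(\log\log n)^2)$ with first-order store, and $O(n\log n)$
suffices.

The proof uses bounded reachability in the heap, which resembles visibility, the property that
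characterises first-order store in name-passing calculi. It makes no
assumption on how data are represented. It also yields the nearly optimal
bound $\Omega(n\log n/\log\log n)$ for the on-line simulation of Sch\"onhage
machines by Kolmogorov--Uspensky machines.
\end{abstract}

\section{Introduction}

Programming languages differ in what they allow a reference to hold. With
\emph{first-order store}, a reference holds a basic value, such as a boolean
or an integer. With \emph{higher-order store}, it may also hold a function, a
record or another reference, so that an assignment can change the shape of the
heap.

The semantic side of this distinction has been studied at length. In game
semantics it is captured by the visibility condition~\cite{HO,AHM}.
Hirschkoff, Qu\'emerais and Sangiorgi~\cite{HQS} have carried the condition
over to the $\pi$-calculus, where there are no references to restrict. Their
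type system assigns to each name a set of names that it may call. This
\emph{visibility function} is transitive, and its value on a name is settled
when the name is created.

Here we take up the same restriction as a question of complexity: how much slower can
a program become when it is limited to first-order store? To see what is at
stake, consider
\[
\mathtt{let}\ r=\mathtt{ref}\ f\ \mathtt{in}\quad
(\lambda z.\,{!r}\,(z+1),\ \dots,\ \lambda z.\,{!r}\,(z+k)).
\]
A later assignment $r:=f'$ brings $f'$ within reach of $k$ old closures in one
step. A first-order assignment cannot do this. It can leave the old closures a
message that describes $f'$, but they must then find $f'$ by following
pointers. Search trees do this in logarithmic time. The question is whether
some cleverer representation does much better.

The closest earlier result is due to Pippenger~\cite{Pip}. He showed that
Lisp without mutation simulates $n$ steps of Lisp with mutation in
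$O(n\log n)$ steps, and that this is optimal for on-line \emph{symbolic}
problems. The inputs of such problems are atoms that can be moved but not
taken apart, and the proof counts the ways of moving them. Ben-Amram and
Galil~\cite{BG} compare pointers with addresses under a similar
incompressibility assumption; see also~\cite{BA,BJM} for discussions of
Pippenger's hypotheses. These counting arguments do not apply when the inputs
are bits, which a program may duplicate, pack into integers or combine by a
code.

A second, older question concerns sharing. In the storage modification
machines of Sch\"onhage~\cite{Sch}, any number of pointers may lead to one
cell. In the machines of Kolmogorov and Uspensky~\cite{KU} that number is
bounded, so the example above is again unavailable. The cost of simulating the
former by the latter is a long-standing problem~\cite{Sch,Gur,Shv,Pet}. The
general upper bound is a logarithmic factor, and these works leave open even
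whether a constant factor suffices. Shvachko~\cite{Shv} obtained separations
for weaker, tree-like machines. Petersen~\cite{Pet} showed that the language
used there does not separate the two original models.

We show that in both cases the logarithmic simulation is optimal up to doubly
logarithmic factors. For a single on-line problem over a finite alphabet, the
worst-case time on inputs of length $n$ is as follows.
\begin{center}
\begin{tabular}{lcc}
 & lower bound & upper bound\\ \hline
higher-order store & $n$ & $O(n)$\\
first-order store & $\Omega(n\log n/(\log\log n)^2)$ & $O(n\log n)$\\
Kolmogorov--Uspensky machines & $\Omega(n\log n/\log\log n)$ & $O(n\log n)$
\end{tabular}
\end{center}
The lower bounds are unconditional and concern total time, so amortisation
does not help. They hold even with integers of polylogarithmic length and
arbitrary unit-cost operations on them. Both follow from one property, which
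we call \emph{stability}: a run can change the visibility of only a few cells.

Cell-probe lower bounds cannot give these results by themselves, since the
fast machine is a cell-probe algorithm with constant cost per letter. We do
borrow two tools from that area: the chronogram of Fredman and Saks~\cite{FS},
and cell sampling~\cite{PTW}, combined as by Larsen~\cite{Lar} (see~\cite{Ko}
for recent progress). We use them only to make a preparatory part of each
query independent of the data. Stability then shows that many different
queries read the same datum from essentially disjoint sets of cells. As in the
bound of Katz and Trevisan for locally decodable codes~\cite{KT}, a small
random sample of the heap then contains too much information. The order of
operations in our hard inputs (static sets, then updates, then a query)
resembles P\u{a}tra\c{s}cu's multiphase problem~\cite{Pat}.

Section~\ref{s:back} recalls the machines and defines the problem.
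Section~\ref{s:vis} introduces visibility and stability, and states the main
theorem. The hard inputs are built in Section~\ref{s:inputs}, and the theorem
is proved in Section~\ref{s:lower}. The appendices contain the proofs of the
auxiliary lemmas.

\section{Background: pointer machines}\label{s:back}

Logarithms are in base $2$, and $[k]=\{0,\dots,k-1\}$.

A \emph{machine} of degree $d\ge2$ and word size $w$ has a heap of
\emph{cells}, named $1,2,\dots$ in order of creation. A cell has $d$
\emph{fields}, each holding a name or $\nil$, and a \emph{word} of $w$ bits.
Its name, fields and word form its \emph{record}. The machine also has $d$
\emph{registers}, each holding a name or $\nil$, and a control word of $w$
bits. The registers, the control word and the number of cells form the
\emph{head}. A \emph{configuration} is a head together with a heap. Initially
the heap is empty.

A step is determined by an arbitrary function of the control word, the current
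input letter, and the names and words of the cells in the registers. It
updates the control word and performs one of the following actions:
\begin{enumerate}
\item copy a register, or $\nil$, into a register;
\item copy into a register a field of a cell held in a register;
\item create a cell, with a chosen word and with fields taken from the
  registers, and put it in a register;
\item assign the word of a cell held in a register (\emph{first-order write});
\item assign the content of a register to a field of a cell held in a register
  (\emph{higher-order write});
\item output a bit and move to the next input letter.
\end{enumerate}
Computation is thus deterministic and \emph{on-line}: each letter is answered
before the next one is seen. The time spent on an input is the number of steps
up to its last output. In the lower bounds, $w$ and the step function may
depend on the input length. The upper bounds use fixed finite programs that
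never inspect names.

\begin{df}[Classes of machines]
A machine \emph{has first-order store} if it makes no higher-order writes, and
is \emph{pure} if it makes no writes of either kind. It is a \emph{Kolmogorov
machine} if, in every reachable configuration, each cell is the target of at
most $d$ fields.
\end{df}

Finite programs with all six actions are, up to constant factors in time,
Sch\"onhage's machines. A machine of Kolmogorov and Uspensky rewrites a
bounded neighbourhood of an active node in a graph of bounded degree.
Representing each edge by two opposite pointers turns it into a Kolmogorov
machine in our sense, with constant slowdown.

\begin{ex}[Functional programs]\label{ex:ml}
Take a call-by-value program with recursion, data constructors and control
operators, whose references hold only booleans and integers of $O(w)$ bits. On
an environment machine, its closures, environments, constructors and
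continuations are records that never change after allocation. (A recursive
closure is passed to its own body, so no cycle has to be tied.) A reference is
a cell whose word is assigned. The program is therefore a machine with
first-order store, and each evaluation step costs a constant number of steps.
\end{ex}

Our problem is simply to interpret commands for a higher-order store.

\begin{df}[The problem \Store]
There are eight variables $z_0,\dots,z_7$, initially $\nil$, that range over
\emph{nodes}. A node has two mutable fields and an immutable bit. The input
letters are the commands
\[
z:=z' \qquad z:=z'.f \qquad z:=\mathtt{node}(z',z'',b) \qquad z.f:=z'
\]
where $z,z',z''$ are variables and $f,b\in\{0,1\}$. Reading a field of $\nil$
gives $\nil$, and assigning one has no effect. After each command, the
required output is the bit of the node in $z_0$, or $0$ if $z_0=\nil$.
\end{df}

Executing the commands directly solves \Store\ in real time, that is, with a
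constant number of steps per letter. The next lemma is standard; its proof is
recalled in Appendix~\ref{a:back}.

\begin{lm}[Logarithmic simulation]\label{l:upper}
\Store\ is solved in time $O(n\log n)$ by a pure machine, and also by a
Kolmogorov machine.
\end{lm}

\section{Visibility for Pointer Machines}\label{s:vis}

The visibility functions of~\cite{HQS} record which names can be reached from
a given name. We borrow the term for a similar notion on heaps, which records
the cells reachable from a given cell and how far away they are.

\begin{df}[Visibility function]
For a configuration $C$, a cell $v$ and $s\ge0$, let $\Delta^s_C(v)$ be the
set of cells reached from $v$ by following at most $s$ pointers of $C$. We say
that $v$ \emph{sees} these cells \emph{within $s$}. The function is empty on
names that are not cells of $C$, and is extended to sets by union.
\end{df}

We have $|\Delta^s_C(v)|\le d^{s+1}$. Transitivity takes the form
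$\Delta^s_C(\Delta^{s'}_C(v))=\Delta^{s+s'}_C(v)$.

In a run, a cell is \emph{rewired} if it is created or one of its fields is
assigned. It is \emph{written} if it is rewired or its word is assigned. It is
\emph{touched} if it is in a register at some point, the beginning of the run
included. Suppose a run leads from $C$ to $C'$, and let $W$ be the set of
written cells. A path of $C'$ that avoids the rewired cells is a path of $C$.
Hence
\begin{gather}
\Delta^s_{C'}(v)\subseteq\Delta^s_C(v)\cup\Delta^s_{C'}(W),\label{e:old}\\
\Delta^s_{C'}(v)\subseteq\Delta^s_C(v)
\quad\text{if $\Delta^s_{C'}(v)$ contains no rewired cell.}\label{e:same}
\end{gather}

\begin{df}[Stability]
A machine is \emph{stable} if, for every run of $t$ steps from a reachable
configuration to a configuration $C'$, and every $s$, at most $t\,d^{s+1}$
cells see a rewired cell within $s$ in $C'$. It is \emph{strongly stable} if
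this holds with `written' in place of `rewired'.
\end{df}

\begin{lm}\label{l:stable}
Machines with first-order store are stable. Pure machines and Kolmogorov
machines are strongly stable.
\end{lm}
\begin{proof}
A run of $t$ steps writes at most $t$ cells. With first-order store, the
visibility of a cell is fixed at its creation and contains no younger cell. So
only the cells created in the run can see a rewired cell. In a pure machine,
all written cells are rewired. In a Kolmogorov machine, any cell is seen
within $s$ by at most $d^{s+1}$ cells.
\end{proof}

The direct interpreter for \Store\ is not stable, as the example in the
introduction shows. Our main result is that no fast interpreter is.

\begin{thm}[Cost of stability]\label{t:main}
For all $d\ge2$ and $\gamma\ge1$ there is $\delta>0$ such that the following
holds for all large $n$. Let a machine of degree $d$ and word size at most
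$(\log n)^\gamma$ solve \Store\ on inputs of length $n$.
\begin{enumerate}
\item If it is stable, then on some input it takes at least
  $\delta\,n\log n/(\log\log n)^2$ steps.
\item If it is strongly stable, then on some input it takes at least
  $\delta\,n\log n/\log\log n$ steps.
\end{enumerate}
\end{thm}

With Lemmas~\ref{l:upper} and~\ref{l:stable}, this gives the table in the
introduction. The first bound applies to the programs of Example~\ref{ex:ml},
and the second also applies to pure machines. The simulation of
Lemma~\ref{l:upper} works for any finite program, so we obtain the following.

\begin{cor}
The worst-case slowdown in the on-line simulation of $n$ steps of a
Sch\"onhage machine is $(\log n)^{1-o(1)}$, both for machines with first-order
store and for Kolmogorov--Uspensky machines. In particular, neither class
admits a real-time simulation.
\end{cor}

The next lemma holds for all machines. It says that a run explores the heap
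along the visibility function of its first configuration, whatever it writes
on the way. The proof is in Appendix~\ref{a:vis}.

\begin{lm}[Discovery]\label{l:disc}
Cut a run from $C$ into two parts, the first possibly empty, and let $P$ be
the set of cells touched by the first part.
\begin{enumerate}
\item The cells of $C$ touched by the run are the nodes of a forest whose
  edges are pointers of $C$ and whose roots are the cells of $C$ in $P$. The
  number of other nodes is at most the length of the second part.
\item For every set $S$ of nodes and every integer $a\ge1$, there are at most
  $|S|/a$ nodes of $S$, called \emph{centres}, such that every downward path
  of $a$ nodes within $S$ contains a centre.
\end{enumerate}
\end{lm}

\section{The Hard Inputs}\label{s:inputs}

The inputs build a large \emph{library} of bit strings, some arrays of
\emph{slots}, and many \emph{selectors}, each pointing to a few slots of every
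array. A \emph{load} makes the slots of one array point to strings. A
\emph{query} moves to a selector, and then \emph{probes} it several times.
Each probe goes through one slot and reads one bit of the string found there.

\begin{ex}[What first-order store can do]
A machine with first-order store can keep the selectors and slots as they are,
and write the index of a string in the word of a slot. A probe must then
search the library for that index. It can instead build a new table of
pointers to strings at each load. A probe must then search that table for the
slot. Either search takes logarithmic time. Copying the strings into the slots
would avoid the search, but we make the strings too long for this. The proof
has to exclude every mixture of these strategies, and every coding of the
strings.
\end{ex}

\subsection{Parameters}

Fix $d$ and $\gamma$, and put $\kappa=\lceil4+\gamma+2\log d\rceil$. Constants
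in $O(\cdot)$ depend only on $d$ and $\gamma$. For an integer $\ell$, define
\begin{gather*}
g=2^{\kappa\lceil\log\ell\rceil},\qquad D=g^4,\qquad\beta=g^5,\qquad
H=\lfloor\ell/\log\beta\rfloor,\\
m_h=2^\ell\beta^h\ \ (0\le h\le H),\qquad K=2^{8\ell},\qquad
A=2^{10\ell},\qquad V=2^{\lfloor\ell/4\rfloor}.
\end{gather*}
There will be $A$ strings of $D$ bits, $K$ selectors, and $H$ arrays. Array
$h$, for $1\le h\le H$, has $m_h\le2^{2\ell}$ slots. The number $g$ is a
common bound for various polylogarithmic quantities.

Given $n$, let $\ell$ be the largest integer with $\ell AD\le n$. Then
$n=O(\ell AD)$ and $\ell=\Theta(\log n)$. Put $a=1$ for the first part of
Theorem~\ref{t:main}, and $a=\lceil\log\ell\rceil$ for the second. For a small
constant $\varepsilon>0$, let
\[
c=\varepsilon\,a\,\ell/(\log\ell)^2 .
\]
\emph{From now on we assume that the machine takes at most $cn$ steps on every
input of length $n$}, hence also on every shorter input. We derive a
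contradiction, which proves the theorem. We need five more quantities:
\begin{gather*}
\lambda=\lceil\log H\rceil+2\log D+2,\qquad\nu=\lfloor\ell/\lambda\rfloor,\\
t_h=44c\ell^2m_h,\qquad\tau=44c\ell,\qquad T=\lfloor\tau/\nu\rfloor .
\end{gather*}
They are the length of a probe, the number of probes in a query, and the time
bounds for a block (defined below), a query and a probe.

\begin{lm}[Parameters]\label{l:par}
If $\varepsilon$ is small enough and then $n$ is large enough, in terms of $d$
and $\gamma$ only, we have:
\begin{enumerate}
\item $g$ bounds $t_h/m_h$, $\tau+d$, $cn/(AD)$, $d^{a+1}$, and the number of
  bits in a record or a head;
\item $g^{48\tau/(aH)}\le2^\ell$, \quad $g^{4T/a}\le\sqrt V$, \quad and \quad
  $g\,d^{T+a+1}\le V$.
\end{enumerate}
\end{lm}

The lemmas of this section are proved in Appendix~\ref{a:inputs}. We use
item~1 freely. For instance, a cell sees at most $g$ cells within $a$.

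\subsection{Selectors, loads and queries}

Selector $u\in[K]$ is given by maps $\sigma_{u,h}:[D]\to[m_h]$, one for each
array. We fix them once and for all, with the following property of random
maps.

\begin{lm}[Selectors]\label{l:sel}
The maps can be chosen so that the following holds for each $h$, with
$m=m_h$. Given any family of at most $m^2$ subsets of $[m]$, call a set
\emph{small} if it has at most $m/2$ elements and is a union of at most $g+1$
members of the family. Then fewer than $m^3$ of the maps $\sigma_{u,h}$ have
their image inside a small set.
\end{lm}

A \emph{table} of depth $k$ is a complete binary tree of nodes whose $2^k$
leaves are its entries. Looking up an entry takes $k+1$ commands. A table is
built from left to right with a stack, using $O(1)$ commands per entry besides
those that obtain the entry.

Let $L\in\{0,1\}^{A\times D}$ be an arbitrary library. The \emph{set-up}
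builds three tables and keeps their roots in three variables:
\begin{itemize}
\item a table of depth $10\ell$ of strings, where string $b$ is a table of $D$
  nodes carrying the bits $L(b,0),\dots,L(b,D-1)$;
\item a table of depth $3\ell$ containing one fresh node for each slot;
\item a table of depth $8\ell$ of selectors, where selector $u$ is a table of
  depth $\lceil\log H\rceil+\log D$ whose entry $(h,e)$ is slot
  $\sigma_{u,h}(e)$ of array $h$.
\end{itemize}
The set-up has length $O(AD+KHD\ell)=O(AD)$, which is at most $n/2$. It is
followed by words of three kinds.
\begin{itemize}
\item A \emph{load} of array $h$ is given by a map $x:[m_h]\to[A/m_h]$. For
  each slot $i$, it assigns string number $iA/m_h+x(i)$ to the first field of
  the slot. We then say that the array \emph{holds} $x$. The length is at most
  $14\ell m_h$.
\item $\mathtt{select}(u)$ looks up selector $u$ and keeps it in a variable.
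  The length is $8\ell+1$.
\item The \emph{probe} $(h,e,j)$ moves $z_0$ from the current selector to its
  entry $(h,e)$, then to the string in that slot, then to entry $j$ of the
  string. The length is $\lambda$, and the last output is bit $j$ of the
  string.
\end{itemize}
A \emph{query} is $\mathtt{select}(u)$ followed by $\nu$ probes, and has
length at most $10\ell$. A \emph{selection of $u$} is $\mathtt{select}(u)$
followed by fewer than $\nu$ probes. There are at most
$K2^{\nu\lambda}\le2^{9\ell}$ selections in all.

A \emph{$0$-block} is a sequence of $\ell m_0$ queries. For $h\ge1$, an
\emph{$h$-block} is a load of array $h$ followed by $\beta$ blocks of index
$h-1$. An $h$-block contains $\ell m_h$ queries, and loads of total length at
most $14\ell Hm_h\le\ell^2m_h$. Its length is thus at most $11\ell^2m_h$.

\subsection{Epochs}

Our hypothesis bounds only the total time. The next lemma turns it into bounds
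on individual blocks, queries and probes.

\begin{lm}[Descent]\label{l:desc}
Let $\mathcal B$ be a set of words. Suppose that, from some configuration,
every concatenation of $k$ words of $\mathcal B$ takes at most $t$ steps. Then
some concatenation of fewer than $k$ of them leads to a configuration from
which every word of $\mathcal B$ takes at most $t/k$ steps.
\end{lm}

Call a configuration \emph{$h$-ready} if every $h$-block takes at most $t_h$
steps from it. After the set-up there is room for at least $n/(44\ell^2m_H)$
blocks of index $H$. By descent we reach an $H$-ready configuration.

Now choose a load $x_h$ for each array $h$, and proceed for $h=H,\dots,1$. From
the current $h$-ready configuration, perform the load $x_h$. By descent, fewer
than $\beta$ blocks of index $h-1$ then lead to an $(h-1)$-ready
configuration. This part of the run, the load included, is \emph{epoch $h$}.
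At the end, one more descent gives a sequence of queries, \emph{epoch $0$},
after which every query takes at most $\tau$ steps. We call the resulting
configuration \emph{final}. In each descent we take the first suitable word in
some fixed order, so that each epoch depends only on $L$ and on the loads
chosen so far.

Three facts will be used.
\begin{enumerate}
\item[(E1)] The input from the start of epoch $h$ to the final configuration,
  extended by any query, is a prefix of an $h$-block. It therefore takes at
  most $t_h\le gm_h$ steps, and the whole input has length at most $n$.
\item[(E2)] In the final configuration, each array $h$ holds $x_h$.
\item[(E3)] For each $u$, a last descent gives a selection of $u$ that takes
  at most $\tau$ steps from the final configuration, and after which every
  probe takes at most $T$ steps. We call it the \emph{chosen} selection of $u$.
\end{enumerate}

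\section{The Lower Bound}\label{s:lower}

We show that every library has a description shorter than $AD$ bits. The
description will contain a small part of the heap, enough to replay many
queries.

\subsection{Fixing the cells touched by selections}

A selection has time to read many cells, and which cells it reads may depend
on the loads. This is the main obstacle to replaying it. The first step
removes this dependence, for one array and for a large number of selectors.

\begin{lm}[Fixed selections]\label{l:fix}
There are an array $h$, with $m=m_h$ slots, a reachable configuration $C$, a
set $F$ of at most $2^{9\ell}g$ names, and a set $X$ containing a fraction at
least $2^{-m/16}$ of the loads of array $h$, with the following property. For
each $x\in X$ there are a final configuration $C_x$ and a set $U_x$ of at
least $2^{7\ell-1}$ selectors such that:
\begin{enumerate}
\item $C_x$ is reached from $C$ in at most $gm$ steps, and array $h$ then
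  holds $x$;
\item for each $u\in U_x$, the chosen selection of $u$, run from $C_x$,
  touches a set $P_x(u)\subseteq F$ of at most $g$ cells.
\end{enumerate}
\end{lm}

The idea is that some epoch accounts for only a fraction $1/H$ of the cells
touched by a selection. Many selections then use the same small sample of that
epoch. The sample and the later epochs take far fewer than $m$ bits to write
down, so they are the same for many loads.

\begin{proof}
In a final configuration, let $Z_h$ be the set of cells that see, within
$a-1$, a cell written since the start of epoch $h$. Thus
$Z_0\subseteq\dots\subseteq Z_H$. We have $|Z_h|\le g^2m_h$: for $a=1$ this
follows from (E1) alone, and otherwise from (E1) and strong stability. The
cells of $Z_h\setminus Z_{h-1}$ are said to have \emph{level} $h$.

\emph{Choosing the array.} Pick the loads $x_1,\dots,x_H$ and a selector $u$
uniformly and independently. The chosen selection of $u$ touches at most
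$\tau+d\le2\tau$ cells. So for some $h\ge1$, it touches on average at most
$2\tau/H$ cells of level $h$. Fix the loads other than $x_h$ so that this
bound still holds. The configuration $C$ at the start of epoch $h$ is now
fixed. Write $x$ for $x_h$, and $C_x$ for the final configuration. Item~1
holds by (E1) and (E2).

Put $k=8\tau/H$. By Markov's inequality, applied twice, at least half of the
loads $x$ have the following property: for at least $K/2$ selectors, the
chosen selection touches at most $k$ cells of level $h$. Fix such an $x$.

\emph{Sampling.} For each of these selectors, apply Lemma~\ref{l:disc} to its
chosen selection, with an empty first part and with $S$ the set of touched
cells of level $h$. This gives at most $k/a$ centres, all in $Z_h$. Divide
$Z_h$ into $g^6$ classes of at most $2m/g^4$ cells each. The centres of a
selector lie in at most $k/a$ classes. By the pigeonhole principle, some union
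$Y$ of at most $k/a\le g$ classes contains all the centres for a set $U_x$ of
selectors with
\[
|U_x|\ \ge\ (K/2)\,g^{-6k/a}\ \ge\ 2^{7\ell-1}.
\]
The last inequality is Lemma~\ref{l:par}(2).

Let $R$ be the set of cells in the registers of $C_x$. The \emph{summary} of
$x$ consists of the head of $C_x$ and the records, in $C_x$, of the cells of
\[
\Delta^a_{C_x}(R\cup Z_{h-1}\cup Y).
\]
Here $|R|\le d$, $|Z_{h-1}|\le m/g^3$ and $|Y|\le2m/g^3$. So the summary has
at most $4m/g$ bits.

Let $u\in U_x$, and let $v$ be a cell of $C_x$ that is touched by the chosen
selection of $u$ and has been written since $C$. We claim that $v$ is in the
summary. If $v$ has fewer than $a-1$ proper ancestors in the forest, it is
seen within $a$ from $R$. Otherwise, $v$ and its $a-1$ nearest ancestors all
lie in $Z_h$. If one of them lies in $Z_{h-1}$, then $v$ is seen within $a$
from $Z_{h-1}$. If none does, they all have level $h$, so one of them is a
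centre and belongs to $Y$. This proves the claim.

\emph{Fixing the summary.} Let $X$ be a largest set of such loads having the
same summary. It contains a fraction at least $2^{-4m/g-2}\ge2^{-m/16}$ of all
loads. Modify $C$ by installing the head and the records of this summary. From
the result, run every selection for at most $\tau$ steps, stopping early if a
cell without a record is touched. Let $F$ be the set of all names touched in
these runs. Then $|F|\le2^{9\ell}g$.

Let $x\in X$ and $u\in U_x$. Every cell of $C_x$ touched by the chosen
selection of $u$ is either in the summary or unchanged since $C$. By induction
on the steps, the run from $C_x$ coincides with one of the runs that define
$F$. This gives item~2.
\end{proof}

\subsection{Disjoint visibilities}

We keep the notation of Lemma~\ref{l:fix}, and fix $x\in X$ in this
subsection. Slots are those of array $h$. A selector $u$ \emph{contains} slot
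$i$ if $i$ is in the image of $\sigma_{u,h}$.

Call a cell of $C_x$ \emph{exposed} if it sees, within $T$, a cell rewired
since $C$. Let $E_x$ be the set of exposed cells. By stability,
\begin{equation}\label{e:exposed}
|E_x|\le gm\,d^{T+1}\le Vm<m^2 .
\end{equation}
For $u\in U_x$, define
\[
B(u)=\Delta^T_{C_x}(P_x(u)\cap E_x).
\]
This is the part of the visibility of the selection that may have changed
since $C$. We have $|B(u)|\le g\,d^{T+1}\le V$. A cell is \emph{heavy} if it
belongs to $B(u)$ for more than $|U_x|/(8V^2)$ selectors $u\in U_x$, and
\emph{light} otherwise. There are at most $8V^3\le m$ heavy cells. Let
$B^-(u)$ be the set of light cells in $B(u)$.

\begin{df}[Scattered slot]
Slot $i$ is \emph{scattered} for $x$ if there is a sequence $u_1,\dots,u_V$ of
selectors of $U_x$, repetitions allowed, that all contain $i$ and whose sets
$B^-(u_1),\dots,B^-(u_V)$ are pairwise disjoint.
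\end{df}

\begin{lm}[Scattering]\label{l:scat}
More than $m/4$ slots are scattered for $x$.
\end{lm}

If a slot is not scattered, a few cells betray its presence in a selector.
The exposed cells of a selection would then say too much about the slots of
the selector. The first step of the proof is the maximal-family argument from
the sunflower lemma of Erd\H{o}s and Rado~\cite{ER}.

\begin{proof}
Let $G$ be the set of scattered slots, and suppose $|G|\le m/4$. For
$i\notin G$, take a longest sequence of selectors of $U_x$ that contain $i$
and have pairwise disjoint sets $B^-(u)$. Its length is less than $V$. The
union $N(i)$ of its sets consists of at most $V^2$ light cells. By maximality,
$B(u)$ meets $N(i)$ for every $u\in U_x$ that contains $i$.

For $v\in E_x$ and $u\in U_x$, put
\[
\psi(v)=\{i\notin G:\Delta^T_{C_x}(v)\cap N(i)\neq\emptyset\},\qquad
\Psi(u)=\bigcup_{v\in P_x(u)\cap E_x}\psi(v).
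\]
Thus $\Psi(u)$ is the set of slots $i\notin G$ such that $B(u)$ meets $N(i)$.
It follows that all the slots of $u$ lie in $G\cup\Psi(u)$. Since the cells of
$N(i)$ are light,
\[
\sum_{u\in U_x}|\Psi(u)|\ \le\ m\cdot V^2\cdot\frac{|U_x|}{8V^2}
\ =\ \frac{m\,|U_x|}{8}.
\]
Hence $|\Psi(u)|\le m/4$ for at least $|U_x|/2\ge2^{7\ell-2}\ge m^3$
selectors.

Consider the family formed by $G$ and the sets $\psi(v)$. It has at most $m^2$
members, by~\eqref{e:exposed}. For each of the selectors above,
$G\cup\Psi(u)$ is a union of at most $g+1$ members and has at most $m/2$
elements. This contradicts Lemma~\ref{l:sel}.
\end{proof}

\begin{rem}[Where higher-order store escapes]
For $a=1$, inequality~\eqref{e:exposed} is the only use of stability. It fails
for the direct interpreter, in which one load exposes every selector. No slot
then needs to be scattered, since all the selectors that contain a slot see
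the cell that represents it.
\end{rem}

\subsection{Compressing the library}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first choose loads whose scattered slots cover many strings. We then choose
a sample of $C$ from which these strings can be read.

\emph{Choosing loads.} Start with an empty set $Q$ of string numbers. Suppose
$|Q|\le A/64$. For a uniformly random load of array $h$, let $\xi$ be the
number of slots that receive a string of $Q$. It is a sum of independent
indicators, and its mean is at most $m/64$. Hence
\[
\Pr[\xi>m/8]\ \le\ \mathbb E[2^\xi]\,2^{-m/8}\ \le\ e^{m/64}\,2^{-m/8}
\ <\ 2^{-m/16}.
\]
So some $x\in X$ has $\xi\le m/8$. Add to $Q$ the strings that $x$ puts in its
scattered slots. Distinct slots receive distinct strings, so by
Lemma~\ref{l:scat} more than $m/8$ of these are new. Repeating this, we obtain
a set $X'\subseteq X$ of at most $A/m$ loads whose scattered slots cover more
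than $A/64$ strings.

\emph{The description.} Let $\Sigma$ be a set of cells of $C$, to be chosen
below. For $x\in X'$, let $W_x$ consist of the cells of $C_x$ that are heavy
or have been written since $C$. Then $|W_x|\le2gm$. The description begins
with $h$, followed by:
\begin{enumerate}
\item[(D1)] the records in $C$ of the cells of
  $\Delta^{T+a}_C(F)\cup\Delta^a_C(\Sigma)$;
\item[(D2)] for each $x\in X'$: the map $x$, the head of $C_x$, and the
  records in $C_x$ of the cells of $\Delta^a_{C_x}(W_x)$.
\end{enumerate}
The decoder knows the machine and the selectors. For each $x\in X'$, each
selection and each probe $(h,e,j)$, it tries to run the selection and then the
probe from $C_x$. It looks for the record of a cell first in the part of (D2)
for $x$, and then in (D1). It gives up if a touched cell has no record.

Every record found in this way is the true record in $C_x$, because all
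written cells appear in (D2). So a completed run, for a selection of $u$,
gives the true bit $j$ of the string that $x$ puts in slot $\sigma_{u,h}(e)$.
The description ends with the bits of $L$ not obtained in this way, in their
natural order. The decoder thus recovers $L$.

\emph{When a run is completed.} Let $x\in X'$ and $u\in U_x$. Consider the
chosen selection of $u$ followed by a probe, which takes at most $T$ steps by
(E3). Apply Lemma~\ref{l:disc}, with the selection as the first part and with
$S$ the set of nodes that are not roots. We get at most $T/a$ centres. A node
of depth less than $a$ is seen within $a$ from its root. Any other node is
seen within $a$ from a centre.

It is therefore enough that the decoder have the records of
$\Delta^a_{C_x}(v)$, for each root or centre $v$. By~\eqref{e:old}, this is so
whenever $v\in W_x$ or $\Delta^a_C(v)$ is covered by (D1). There are three
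cases.
\begin{itemize}
\item $v$ is a root. Then $v\in P_x(u)\subseteq F$, and (D1) covers
  $\Delta^a_C(v)$.
\item $v$ is a centre whose root is not exposed. Its depth is at most $T$, so
  $v\in\Delta^T_C(F)$ by~\eqref{e:same}. By transitivity, (D1) covers
  $\Delta^a_C(v)$.
\item $v$ is a centre whose root is exposed. Then $v\in B(u)$. If $v$ is heavy
  or is not a cell of $C$, then $v\in W_x$. Otherwise it suffices that
  $v\in\Sigma$.
\end{itemize}
Hence the run is completed as soon as $\Sigma$ contains a certain set of at
most $T/a$ cells of $C$, all in $B^-(u)$. This set does not depend on
$\Sigma$.

\emph{Choosing the sample.} Put each cell of $C$ in $\Sigma$ independently,
with probability $g^{-4}$. Fix $x\in X'$, a slot $i$ scattered for $x$, and
$j\in[D]$. Each of the selectors $u_1,\dots,u_V$ for $i$ has a probe that
reads bit $j$ of the string in slot $i$. The sufficient condition above holds
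for that probe with probability at least $g^{-4T/a}\ge V^{-1/2}$. These $V$
events are independent, since the sets $B^-(u_k)$ are disjoint. They all fail
with probability at most $e^{-\sqrt V}$.

There are at most $AD$ triples $(x,i,j)$, and $AD\,e^{-\sqrt V}<1/2$ for large
$n$. Moreover, $C$ has at most $cn\le gAD$ cells, so $|\Sigma|\le2AD/g^3$ with
probability at least $1/2$. We can therefore fix a sample of at most that size
for which the decoder obtains every bit of every string of $Q$. These are more
than $AD/64$ bits.

\emph{The length.} In (D1), the cells seen from $F$ take at most
$2^{9\ell}g\,d^{T+a+1}\cdot g\le2^{9\ell}Vg\le A$ bits. The cells seen from
$\Sigma$ take at most $|\Sigma|g^2\le2AD/g$ bits. In (D2), each load takes
$O(g^3m)$ bits, for a total of $O(g^3A)=O(AD/g)$. Delimiters add at most a
constant factor to these parts. The whole description has at most
\[
AD-AD/64+O(AD/g)\ <\ AD
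\]
bits, for large $n$.

The decoder does not depend on $L$, and $L$ was arbitrary. But there are
$2^{AD}$ libraries, and fewer descriptions of less than $AD$ bits. This
contradiction shows that some input takes more than $cn$ steps. Since
$\ell=\Theta(\log n)$, the two choices of $a$ give the two bounds.
\end{proof}

\section{Conclusions and Future Work}

Visibility was introduced to describe what programs with first-order store can
observe. A similar notion, heap reachability graded by distance, limits how fast they can compute. The
proof needs only that a run changes the visibility of few cells. This is why
it covers both immutable pointers and bounded sharing, two restrictions that
are otherwise incomparable.

The bounds are not exactly tight. A factor $(\log\log n)^2$ remains for
first-order store, and a factor $\log\log n$ for Kolmogorov machines. Such
factors enter through the ratio between epochs, the sampling rate and the
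length of a probe. We expect that $n\log n$ is the right answer in both cases,
but have no proof.

The results concern deterministic on-line computation, and the proof uses the
on-line constraint when it replays different probes from one configuration.
Arrays indexed by integers are outside the model. So is lazy evaluation, since
updating a shared thunk may change the visibility of many cells. Finally, it
would be interesting to have a cost semantics for the typed $\pi$-calculus
of~\cite{HQS} under which its typing rules imply stability.

\begin{thebibliography}{99}
\bibitem{AHM} S. Abramsky, K. Honda and G. McCusker. A fully abstract game
semantics for general references. In \emph{LICS}, 1998.
\bibitem{BA} A. M. Ben-Amram. Notes on Pippenger's comparison of pure and
impure LISP. Manuscript, DIKU, 1996.
\bibitem{BG} A. M. Ben-Amram and Z. Galil. On pointers versus addresses.
\emph{J. ACM}, 39(3), 1992.
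\bibitem{BJM} R. Bird, G. Jones and O. de Moor. More haste, less speed: lazy
versus eager evaluation. \emph{J. Funct. Program.}, 7(5), 1997.
\bibitem{ER} P. Erd\H{o}s and R. Rado. Intersection theorems for systems of
sets. \emph{J. London Math. Soc.}, 35, 1960.
\bibitem{FS} M. L. Fredman and M. E. Saks. The cell probe complexity of
dynamic data structures. In \emph{STOC}, 1989.
\bibitem{Gur} Y. Gurevich. On Kolmogorov machines and related issues.
\emph{Bull. EATCS}, 35, 1988.
\bibitem{HQS} D. Hirschkoff, I. Qu\'emerais and D. Sangiorgi. First-order
store and visibility in name-passing calculi. arXiv preprint, April 2025.
\bibitem{HO} J. M. E. Hyland and C.-H. L. Ong. On full abstraction for PCF:
I, II, and III. \emph{Inf. Comput.}, 163(2), 2000.
\bibitem{KT} J. Katz and L. Trevisan. On the efficiency of local decoding
procedures for error-correcting codes. In \emph{STOC}, 2000.
\bibitem{Ko} Y. K. Ko. An $\Omega((\log n/\log\log n)^2)$ cell-probe lower
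bound for dynamic Boolean data structures. arXiv:2603.25914, 2026.
\bibitem{KU} A. N. Kolmogorov and V. A. Uspensky. On the definition of an
algorithm. \emph{Uspekhi Mat. Nauk}, 13(4), 1958.
\bibitem{Lar} K. G. Larsen. The cell probe complexity of dynamic range
counting. In \emph{STOC}, 2012.
\bibitem{PTW} R. Panigrahy, K. Talwar and U. Wieder. Lower bounds on near
neighbor search via metric expansion. In \emph{FOCS}, 2010.
\bibitem{Pat} M. P\u{a}tra\c{s}cu. Towards polynomial lower bounds for dynamic
problems. In \emph{STOC}, 2010.
\bibitem{Pet} H. Petersen. A note on Kolmogorov-Uspensky machines.
arXiv:1211.5544, 2012.
\bibitem{Pip} N. Pippenger. Pure versus impure Lisp. \emph{ACM Trans. Program.
Lang. Syst.}, 19(2), 1997.
\bibitem{Sch} A. Sch\"onhage. Storage modification machines. \emph{SIAM J.
Comput.}, 9(3), 1980.
\bibitem{Shv} K. V. Shvachko. Different modifications of pointer machines and
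their computational power. In \emph{MFCS}, 1991.
\end{thebibliography}

\appendix

\section{Section~\ref{s:back}: The Logarithmic Simulation}\label{a:back}

\begin{proof}[Proof of Lemma~\ref{l:upper}]
Give each node a serial number, represented as a list of $O(\log n)$ bits.
Variables hold numbers. A binary trie maps the number of a node to its bit and
to the numbers in its fields. A command needs a constant number of lookups and
updates in the trie, and at most one increment of a counter. Each takes
$O(\log n)$ steps.

A pure machine updates the trie by copying a path. A Kolmogorov machine
updates it in place, and copies a number whenever it stores one. No cell then
has more than a constant number of incoming pointers. The same representation
applies to the heap of any finite program.
\end{proof}

\section{Additional Material for Section~\ref{s:vis}}\label{a:vis}

\begin{proof}[Proof of Lemma~\ref{l:disc}]
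Let $v\notin P$ be a touched cell of $C$. It first enters a register in the
second part, by a step that reads a field of a cell $v'$ touched earlier. Any
name put in a field during the run, by creation or by assignment, was in a
register beforehand. So this field has not been set during the run. Hence $v'$
is a cell of $C$, and it points to $v$ in $C$. Make $v'$ the parent of $v$.
Parents are touched before their children, so we obtain a forest. Each step of
the second part adds at most one node.

For the second item, divide $S$ according to depth modulo $a$, and take a
smallest of the $a$ classes. It has at most $|S|/a$ nodes. A downward path of
$a$ nodes has one node in each class of depths.
\end{proof}

\section{Additional Material for Section~\ref{s:inputs}}\label{a:inputs}

\begin{proof}[Proof of Lemma~\ref{l:par}]
We have $g\ge\ell^\kappa$, and $c\le\ell$ for large $\ell$. The quantities
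$t_h/m_h$, $\tau+d$ and $cn/(AD)$ are $O(\ell^3)$. There are at most $cn$
cells, so a name has $O(\ell)$ bits, and a record or a head has
$O(\ell^\gamma)$ bits. Also $d^{a+1}\le d^{2\lceil\log\ell\rceil}\le g$. This
gives item~1.

For item~2, note that $\log g$ and $\lambda$ are $O(\log\ell)$, that
$H=\Omega(\ell/\log\ell)$, and that $T\le88c\lambda$. Therefore
\[
\frac{\tau}{aH}\log g=O(\varepsilon\ell),\qquad
\frac Ta\log g=O(\varepsilon\ell),\qquad T=O(\varepsilon\ell),
\]
with constants independent of $\varepsilon$. Since
$\log V=\lfloor\ell/4\rfloor$ and $\log(g\,d^{a+1})=O(\log\ell)$, the three
inequalities hold for small $\varepsilon$ and large $\ell$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sel}]
Fix $h$, and choose all values $\sigma_{u,h}(e)$ uniformly and independently.
A family can be written as a list of $m^2$ subsets, with repetitions, so there
are at most $2^{m^3}$ families. Each has at most $m^{2(g+1)}$ small sets. The
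image of a given map lies in a small set with probability at most
\[
m^{2(g+1)}\,2^{-D}\ \le\ 2^{4\ell(g+1)-D}\ \le\ 2^{-D/2}.
\]
So the probability that this happens to $m^3$ maps, for some family, is at
most $2^{m^3}K^{m^3}2^{-m^3D/2}$. This is less than $1$, because
$D/2>8\ell+1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:desc}]
Otherwise we could choose, $k$ times in succession, a word that takes more
than $t/k$ steps from the current configuration. Their concatenation would
take more than $t$ steps.
\end{proof}

\end{document}
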